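\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}\newcommand{\WW}{\mathbb W}\newcommand{\bS}{\mathbf S}
\newcommand{\cM}{\mathcal M}\newcommand{\bcM}{\overline{\mathcal M}}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
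\newcommand{\sK}{\mathsf K}\newcommand{\sJ}{\mathsf J}\newcommand{\sT}{\mathsf T}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\IH}{\mathit{IH}}

\title[Automorphic representations in the cohomology of $\overline{\mathcal M}_{3,n}$]{Quartic surfaces and automorphic representations in the cohomology of $\overline{\mathcal M}_{3,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for $n\le19$, the $\ell$-adic Galois representations attached to the canonical forms on the moduli space $\overline{\mathcal M}_{3,n}$ of stable pointed curves of genus three are automorphic of level one, for $\ell$ in a set of primes of positive density. For odd $n$, these forms are Teichm\"uller modular forms which do not come from $\mathcal A_3$. Using plane sections of quartic surfaces, we construct an algebraic correspondence from $\overline{\mathcal M}_{3,n}$ to the cohomology of a Shimura variety for $\mathrm{SO}(19,2)$, and we show by a computation in the Jacobian ring that it is injective on canonical forms. As an application, we identify all these representations for $n\le17$ and almost all $\ell$. In particular, $H^{23}(\overline{\mathcal M}_{3,17})$ contains the six-dimensional Galois representations of the cusp forms $\Delta_{23,13,5}$ and $\Delta_{23,15,3}$ of Chenevier and Renard, as was conjectured on the basis of point counts.
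\end{abstract}
\maketitle

\section{Introduction}\label{S1}

In genus at most two, the cohomology of the moduli spaces $\bcM_{g,n}$ of stable pointed curves is described by modular forms. The reason is that $\cM_{1,1}$ and $\cM_2$ are open in the Shimura varieties $\mathcal A_1$ and $\mathcal A_2$. Kiem \cite{Ki} has recently combined Eichler-Shimura theory and Petersen's theorem \cite{Pet} into a closed formula for the equivariant Hodge-Deligne polynomials of all $\bcM_{2,n}$. His graph sum holds in every genus, and the only new input it needs in genus three is the cohomology of the symplectic local systems $\VV_\lambda$ on $\cM_3$.

Here the link with Shimura varieties breaks down. The Torelli morphism $\cM_3\to\mathcal A_3$ has degree two. For $|\lambda|$ even, one can still use $\mathcal A_3$, which was treated by Ta\"ibi \cite{Tai2}. For $|\lambda|$ odd, $\VV_\lambda$ has no cohomology on $\mathcal A_3$, and no Hecke operators are known on its cohomology on $\cM_3$. Nevertheless, the Langlands program predicts that this cohomology is automorphic. Assuming so, Bergstr\"om and Faber \cite{BF} determined $H^*(\bcM_{3,n})$ for $n\le14$. Unconditional results are available for small $n$ and in low degrees \cite{CLP,BIKL}.

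From $n=17$ on, new \emph{Teichm\"uller motives} are expected. Bergstr\"om's point counts led to the conjecture that the first two occur for $\lambda=(11,3,3)$ and $(7,7,3)$, and that they belong to two cusp forms on $\GL_6$ found by Chenevier and Renard \cite{CR}; see \cite{CFG} and \cite[\S4.3]{BF}. The purpose of this paper is to prove that these motives do occur, as part of an automorphy theorem for all $n\le19$. The Shimura variety that we use is the moduli space of quartic K3 surfaces.

For a partition $\lambda$ of $n$, let $V_\lambda$ be the Specht module and $\lambda'$ the conjugate partition. Since $\bcM_{3,n}$ has dimension $n+6$, its middle cohomology is built from the spaces
\[H_\lambda=\mathrm{Hom}_{\bS_n}\big(V_{\lambda'},H^{n+6}(\bcM_{3,n})\big).\]
Let $\sT_{\lambda,\ell}$ be the sum, with multiplicities, of those Jordan-H\"older factors of the Galois representation $H_\lambda\otimes\overline\QQ_\ell$ which have $n+6$ as a Hodge-Tate weight. This is the part of $H_\lambda$ which accounts for the canonical forms $H_\lambda^{n+6,0}$. It vanishes unless $n\ge15$ and $\lambda$ has at most three rows.

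\subsection{From curves to quartic surfaces}
Let $S$ be a dense affine open subscheme of the moduli stack of smooth quartic surfaces over $\QQ$. Let $\TT$ be the local system of rank $21$ with fibers $H^2_{\rm prim}(X,\QQ(1))$, and let $\TT^{[n]}\subset\TT^{\otimes n}$ be the local system of traceless tensors. A quartic surface with $n$ points on a plane section determines both a pointed curve of genus three and a pointed K3 surface.

\begin{theoA}[\S\ref{S4}]
This correspondence is defined over $\QQ$ and induces an $\bS_n$-equivariant map
\[\Theta:H^{n+6}(\bcM_{3,n})\longrightarrow H^n(S,\TT^{[n]})(-3),\]
which is injective on $H^{n+6,0}(\bcM_{3,n})$ for all $n\le19$.
\end{theoA}

The bound is optimal for this map, since $S$ is affine of dimension $19$. K3 surfaces have been used in the birational geometry of $\bcM_{g,n}$ since the work of Mukai; see for instance \cite{FV}, and \cite{Ma} for the relation between pointed K3 surfaces and orthogonal modular forms. In our case the coplanar configurations have codimension $n-3$, so $\Theta$ is a Gysin map and its injectivity is not a birational statement. We prove it by computing an infinitesimal invariant in the sense of Griffiths, Green and Voisin \cite{Voi}.

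\subsection{Automorphy}
For $\lambda=(\lambda_1,\lambda_2,\lambda_3)$, let
\begin{equation}\label{Sigma}
\Sigma_\lambda=\{1,3,5,\dots,25\}\smallsetminus\{|21-2\lambda_1|,\ 23-2\lambda_2,\ 25-2\lambda_3\}.
\end{equation}
We refer to \S\ref{S2.2} for the weights of a cuspidal representation $\pi$ and of the symbol $\pi[d]$, and for the Galois representation $r_\ell(\pi)$.

\begin{theoB}[\S\ref{S5}]
There is a set of primes $\ell$ of positive density such that for every partition $\lambda$ of $n\le19$,
\[\sT_{\lambda,\ell}\cong r_\ell(\pi_1)\oplus\dots\oplus r_\ell(\pi_h),\qquad h=\dim H_\lambda^{n+6,0}.\]
Each $\pi_j$ is a regular self-dual cuspidal representation of some $\GL_m$ over $\QQ$, of level one and motivic weight $n+6$. The weights of $\pi_j[20-n]$ are distinct elements of $\pm\Sigma_\lambda$, so that $m\le20/(20-n)$. For $n\le17$, this holds for all but finitely many $\ell$.
\end{theoB}

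In particular, the $L$-function of $\sT_{\lambda,\ell}$ is entire and has a functional equation of conductor one. The representation $\sT_{\lambda,\ell}$ is also the part of the Euler characteristic $e_c(\cM_3,\VV_\lambda)$ with the widest range of Hodge-Tate weights (Corollary \ref{euler}). We make no claim about the other constituents of $H^*(\bcM_{3,n})$, which carry no canonical forms.

\subsection{The first Teichm\"uller motives}
For $n\le17$, the constraints coming from the Shimura variety determine the $\pi_j$.

\begin{theoC}[\S\ref{S6}]
For $n\le17$, the space $H^{n+6,0}_\lambda$ is one-dimensional for the five partitions below, and zero otherwise. For all but finitely many $\ell$, the representation $\sT_{\lambda,\ell}$ is irreducible and isomorphic to $r_\ell(\pi)$, with $\pi$ as follows.
\begin{center}\upshape
\begin{tabular}{@{}clll@{}}
\toprule
$n$&$\lambda$&$\pi$&Hodge-Tate weights\\ \midrule
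$15$&$(5,5,5)$&$\Delta_{21,5}$&$0,8,13,21$\\
$16$&$(8,4,4)$&$\Sym^2\Delta_{11}$&$0,11,22$\\
$17$&$(9,5,3)$&$\Delta_{23,9}$&$0,7,16,23$\\
$17$&$(11,3,3)$&$\Delta_{23,13,5}$&$0,5,9,14,18,23$\\
$17$&$(7,7,3)$&$\Delta_{23,15,3}$&$0,4,10,13,19,23$\\ \bottomrule
\end{tabular}
\end{center}
\end{theoC}

The second row comes from $\mathcal A_3$. The other four were predicted in \cite{CFG}, and the last two are the Teichm\"uller motives mentioned above. The first row says that the Galois representation of the Teichm\"uller modular form $\chi_9=\sqrt{\chi_{18}}$ is that of the genus two Siegel cusp form of type $\Sym^4\otimes\det^{10}$. Our proof uses no point counts.

\subsection*{Layout}
In \S\ref{S2}, we recall facts on canonical forms and on automorphic representations. In \S\ref{S3}, we study multiplication in the Jacobian ring of a general quartic surface. Theorems A, B and C are proved in \S\ref{S4}, \S\ref{S5} and \S\ref{S6}.

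\subsection*{Conventions}
For each $\ell$ we fix an isomorphism $\overline\QQ_\ell\cong\CC$, and $\QQ_\ell(-1)$ has Hodge-Tate weight $1$. Projective spaces parametrize lines. Theorems B and C use Arthur's endoscopic classification \cite{Art}, and so depend on its inputs, including the twisted weighted fundamental lemma; see \cite{AGIKMS} for a discussion. Theorem A is independent of it.

\section{Preliminaries}\label{S2}

\subsection{Canonical forms and concomitants}
Let $\EE$ be the Hodge bundle and $\mathbb S_\lambda$ the Schur functor. Each forgetful morphism $\bcM_{3,k+1}\to\bcM_{3,k}$ pushes its relative dualizing sheaf forward to $\EE$. Hence
\[H^{n+6,0}(\bcM_{3,n})=H^0(\bcM_3,K_{\bcM_3}\otimes\EE^{\otimes n}),\qquad H_\lambda^{n+6,0}=H^0(\bcM_3,K_{\bcM_3}\otimes\mathbb S_\lambda\EE),\]
where $\bS_n$ permutes the factors with a sign. The following lemma is essentially contained in \cite{CFG}.

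\begin{lemm}\label{conc}
If $H_\lambda^{n+6,0}\ne0$, then $\lambda$ has at most three rows, $n\ge15$ and $\lambda_3\ge20-n$. For $n\le17$, the dimension of $H^{n+6,0}_\lambda$ is as stated in Theorem C.
\end{lemm}
\begin{proof}
Let $U$ be the space of linear forms in three variables. The quartics with at worst nodes form an open subset of $\PP(\Sym^4U)$ with complement of codimension two, and its quotient by $\mathrm{PGL}_3$ is open in $\bcM_3$. On this subset,
\[\EE=U\otimes\det U\otimes\cO(1),\qquad K_{\bcM_3}=(\det U)^{-20}\otimes\cO(-15).\]
Therefore $H_\lambda^{n+6,0}$ embeds into
\[\mathrm{Hom}_{\GL(U)}\big(\Sym^{n-15}(\Sym^4U)\otimes(\det U)^{20-n},\ \mathbb S_\lambda U\big).\]
This proves the first statement. It also gives the upper bounds in the second, because $\Sym^2\Sym^4=\mathbb S_{(8)}\oplus\mathbb S_{(6,2)}\oplus\mathbb S_{(4,4)}$.

For the existence, we use the sections $\chi_9$ of $(\det\EE)^9$ and $\chi_{4,0,8}$ of $\Sym^4\EE\otimes(\det\EE)^8$. Here $\chi_9^2=\chi_{18}$ and $\chi_{4,0,8}$ are Siegel cusp forms, and $\chi_{4,0,8}/\chi_9$ is the universal quartic \cite{CFG}. Both sections vanish on $\delta_0$. They also vanish on $\delta_1$, since $\chi_{18}$ vanishes on $\mathcal A_1\times\mathcal A_2$, and the restriction of $\chi_{4,0,8}$ to this locus lies in $\bigoplus_jS_{8+j}(\mathrm{SL}_2(\ZZ))\otimes S_{4-j,8}(\mathrm{Sp}_4(\ZZ))=0$. Now $K_{\bcM_3}=(\det\EE)^{13}(-2\delta_0-2\delta_1)$. So for $k=0,1,2$, the components of $\chi_9^{2-k}\chi_{4,0,8}^k$ are nonzero canonical forms of the required types on $\bcM_{3,15+k}$.
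\end{proof}

\subsection{Automorphic representations}\label{S2.2}
We call a self-dual cuspidal representation $\pi$ of $\GL_m$ over $\QQ$ \emph{regular} if its infinitesimal character is $(w_1/2,\dots,w_m/2)$ for integers $w_1>\dots>w_m$ of the same parity. We call the $w_i$ the \emph{weights} of $\pi$, and $w_1$ its \emph{motivic weight}. The weights of the symbol $\pi[d]$ are the $md$ numbers $w_i+k$ with $k=d-1,d-3,\dots,1-d$. We write $[d]$ when $\pi$ is the trivial character.

Attached to $\pi$ is a semisimple $m$-dimensional Galois representation $r_\ell(\pi)$, with $L$-function $L(s-w_1/2,\pi)$. It is pure of weight $w_1$, has Hodge-Tate weights $(w_1+w_i)/2$, and satisfies local-global compatibility away from $\ell$ \cite[Theorem 2.1.1]{BLGGT}.

\begin{lemm}\label{irred}
Given finitely many regular self-dual $\pi$, the $r_\ell(\pi)$ are all irreducible for $\ell$ in a set of positive density. If $m\le6$ for each $\pi$, this holds for all but finitely many $\ell$.
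\end{lemm}
\begin{proof}
By \cite[Theorem 1.7]{PT}, each $\pi$ has a CM field of coefficients such that irreducibility holds at all the conjugation invariant primes above a set of $\ell$ of density one. Take the $\ell$ in all these sets whose Frobenius is complex conjugation in a Galois CM field containing all the coefficient fields. The second statement is due to Hui \cite{Hui}.
\end{proof}

In the next theorem, the subscripts are the positive weights.

\begin{theo}\label{lists}
The regular self-dual cuspidal representations in the following ranges are as listed.
\begin{enumerate}
\item \cite[Theorem F]{CL} Level one and motivic weight at most $17$: $1$, $\Delta_{11}$, $\Delta_{15}$, $\Delta_{17}$. Level one and motivic weight $21$ or $22$: $\Delta_{21}$, $\Delta_{21,5}$, $\Delta_{21,9}$, $\Delta_{21,13}$, $\Sym^2\Delta_{11}$.
\item \cite[Theorem 3]{CT} Level one and motivic weight $23$: two representations $\Delta_{23}$; the $\Delta_{23,v}$ with $v=7,9,13$; the $\Delta_{23,v,u}$ with
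\[(v,u)=(13,5),\ (15,3),\ (15,7),\ (17,5),\ (17,9),\ (19,3),\ (19,11);\]
and $\Delta_{23,21,17,11,3}$.
\item \cite[Introduction]{La} Conductor $2$ and motivic weight at most $17$, the superscript being the local root number at $2$:
\[E_7^+,\ E_9^-,\ E_{13}^+,\ E_{13}^-,\ E_{15}^+,\ E_{17}^-,\ E_{15,5}^-,\ E_{17,5}^+,\ E_{17,7}^-,\ E_{17,9}^+.\]
\end{enumerate}
\end{theo}

\section{The Jacobian ring of a general quartic surface}\label{S3}

Let $W$ be the space of linear forms in four variables, and let $F\in\Sym^4W$ define a smooth surface $X$. Let $R=\Sym W/(\partial_1F,\dots,\partial_4F)$ be the Jacobian ring, and put
\[A=R_3,\qquad B=R_4,\qquad \dim A=16,\qquad\dim B=19.\]
The normal bundle sequence of $X$ gives maps $A\to H^1(T_X(-1))$ and $B\to H^1(T_X)$, compatible with multiplication by $W$. The second identifies $B$ with the tangent space of the moduli stack at $X$. Contraction with a generator $\omega$ of $H^{2,0}(X)$ identifies $B$ with $H^{1,1}_{\rm prim}(X)$, and the cup product becomes a multiple of the product $R_4\times R_4\to R_8\cong\CC$ \cite[Chapter 6]{Voi}.

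The next proposition says that every nonzero linear form is a Lefschetz element in degree three. Statements of this kind for general complete intersections are studied in \cite{BMMN}.

\begin{prop}\label{nzd}
For general $F$, we have $sa\ne0$ for all nonzero $s\in W$ and all nonzero $a\in A$.
\end{prop}
\begin{proof}
Suppose that $sa=0$. Then $s\tilde a=\sum v_j\partial_jF$ for a lift $\tilde a$ of $a$ and some $v_j\in W$. Let $P=\ker s\subset W^*$ and $v=(v_j)|_P\in\mathrm{Hom}(P,W^*)$. If $v=0$, then $s$ divides all $v_j$, and $a=0$. So $v\neq0$, and $F$ is in the kernel of
\[D_v:\Sym^4W\to\Sym^4P^*,\qquad (D_vF)(x)=dF_x(v(x)).\]
The pairs $(P,[v])$ form a variety of dimension $14$, while $\dim\Sym^4P^*=15$. It therefore suffices to show that the pairs for which $D_v$ has corank $c$ form a set of dimension at most $14-c$.

Suppose that $v(P)\not\subset P$. Let $s'=s\circ v\in P^*$ and $P'=\ker s'$. Since $D_v(sG)=s'G|_P$, the map $D_v$ sends the multiples of $s$ onto the multiples of $s'$. So it has the same cokernel as the map $\Sym^4P^*\to\Sym^4P'^*$ defined by $v:P'\to P$. Repeating this step, we reach a subspace $P_0\subset P$, of dimension $k\ge0$, such that $v$ restricts to an endomorphism $v_0$ of $P_0$ and $c$ is the corank of $v_0$ acting on $\Sym^4P_0^*$. The triples $(P_0\subset P,[v])$ with $v(P_0)\subset P_0$ form a variety of dimension
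\[3+k(3-k)+11-k(4-k)=14-k,\]
and $v\mapsto v_0$ is linear and surjective. It remains to show that corank $c$ occurs in codimension at least $c-k$ in $\mathfrak{gl}_k$. We may ignore $v_0=0$ when $k=3$, since $v\ne0$.

There is nothing to prove if $c\le k$, and this always holds for $k\le1$. Let $c>k\ge2$. If $v_0=0$, then $k=2$ and $c=5$, and the codimension is $4$. A nonzero scalar has $c=0$. Any other $v_0$ degenerates under conjugation and scaling to a nilpotent of rank one, which has corank $1$ for $k=2$ and $5$ for $k=3$. So $c\le k+2$. On the other hand, $c\ge2$ means that two distinct monomials of degree four have weight zero. This imposes two independent linear conditions on the eigenvalues of $v_0$, so the codimension is at least $2$.
\end{proof}

Choose a basis $a_1,\dots,a_{16}$ of $A$, and define $\Phi:W^{\otimes16}\to B^{\otimes16}$ by
\[\Phi(w_1\otimes\dots\otimes w_{16})=\sum_{g\in\bS_{16}}\mathrm{sgn}(g)\,w_1a_{g(1)}\otimes\dots\otimes w_{16}a_{g(16)}.\]

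\begin{prop}\label{Phi}
The image of $\Phi$ consists of traceless tensors. For general $F$, the map $\Phi$ is injective.
\end{prop}
\begin{proof}
The product $(wa)(w'a')\in R_8$ is symmetric in $a$ and $a'$, so every contraction kills the image.

For the injectivity, we use Eisenbud's argument for $1$-generic matrices \cite{Eis}. Consider the $16\times64$ matrix of linear forms on $(B^*)^{\oplus16}$ defined by the multiplication $A\otimes W^{\oplus16}\to B^{\oplus16}$. By Proposition \ref{nzd}, every nonzero linear combination of its rows has $64$ linearly independent entries. The locus where the rank drops is thus a union, over $\PP(A)$, of linear spaces of codimension $64$. So it has the expected codimension $64-15$, and the Eagon-Northcott complex is a minimal free resolution of the ideal of maximal minors. In particular, these minors are linearly independent. The minors which use one column from each copy of $W$ are the images under $\Phi$ of a basis of $W^{\otimes16}$.
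\end{proof}

\section{From plane quartics to quartic surfaces}\label{S4}

In this section, we construct $\Theta$ and prove Theorem A.

\subsection{The correspondence}
Let $\cX\to S$ be the universal quartic surface and $\cX^n$ its $n$-fold fibered power. Let $Y\to S$ be the scheme of plane sections, with fibers $\PP^3$, and let $\cC\subset Y\times_S\cX$ be the universal plane section. In $\cY=Y\times_S\cX^n$, let $\cC_1,\dots,\cC_n$ be the pullbacks of $\cC$, and let $Z=\cC_1\cap\dots\cap\cC_n$.

Plane sections of a smooth surface are reduced and connected. Hence $Z$ is an irreducible complete intersection of dimension $n+22$. It is smooth in codimension one, and therefore normal. Likewise, each fiber of $Z\to S$ is an integral complete intersection.

Choose an $\bS_n$-equivariant projective resolution $\tilde Z\to Z$ over $\QQ$, on which the rational map to the coarse space of $\bcM_{3,n}$ becomes a morphism $p$. The projection $q:\tilde Z\to\cX^n$ is proper, and we obtain
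\[q_*p^*:H^{n+6}(\bcM_{3,n})\longrightarrow H^{3n}(\cX^n)(n-3).\]
The projector from the cohomology of the fibers of $\cX^n\to S$ onto $\TT^{[n]}(-n)$ is induced by an $\bS_n$-equivariant relative correspondence $e$, built from diagonals and hyperplane classes. Replacing $e$ by a polynomial in $e$, we may assume that it is idempotent on $H^*(\cX^n)$. Since the Leray spectral sequence degenerates, $eH^{3n}(\cX^n)=H^n(S,\TT^{[n]})(-n)$. We define
\[\Theta=e\,q_*p^*.\]

For the rest of the section, let $n\le19$ and $i=19-n$. We fix a nonzero canonical form $\eta$ in the $V_{\lambda'}$-isotypic part, and we must show that $\Theta(\eta)\neq0$. By Lemma \ref{conc}, $\lambda$ has three rows and $\lambda_3\ge i+1$. We work over $\CC$, at a general point $X$ of $S$, and we ignore nonzero constant factors.

\subsection{An infinitesimal criterion}
The class $q_*p^*\eta$ lies in $F^{2n+3}H^{3n}(\cX^n)$, so it has an image
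\[\delta\in H^{n-3}\big(X^n,\Omega^{2n+3}_{\cX^n}|_{X^n}\big).\]
Filter the coefficient bundle by the number of differentials coming from $S$. The graded pieces of this filtration $L^\bullet$ are $\bigwedge^rB^*\otimes\Omega_{X^n}^{2n+3-r}$. We say that
\[\theta\in\textstyle\bigwedge^nB^*\otimes H^{n+3,n-3}(X^n)\]
is a \emph{leading term} of $\delta$ if $\delta$ and $\theta$ are the images of a common class in $H^{n-3}(X^n,L^n)$. Let $T=\CC\omega\oplus B\oplus\CC\bar\omega$ be the primitive cohomology of $X$.

\begin{lemm}\label{crit}
If $\delta$ has a nonzero leading term $\theta$ in the $V_{\lambda'}$-isotypic part of $\bigwedge^nB^*\otimes T^{[n]}$, then $\Theta(\eta)\ne0$.
\end{lemm}
\begin{proof}
Let $e_\lambda$ be the product of $e$ with the projector onto the $V_{\lambda'}$-isotypic part. Relative correspondences act $\cO_S$-linearly on the spectral sequence of the filtered sheaf $\Omega^{2n+3}_{\cX^n}$, and its formation commutes with restriction to the general point $X$. So $e_\lambda$ acts on the spectral sequence of $L^\bullet$, and on the $E_1$-page it acts by the fiberwise projector.

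The $r$-th column of $e_\lambda E_1$ involves only tensors in $T^{\otimes n}$ of Hodge type $(2n+3-r,r-3)$. For $r<n$, these are sums of tensors with at least four factors $\omega$, so they contain only Specht modules whose first row has length at least four. The first row of $\lambda'$ has length three. Hence $e_\lambda E_1$ vanishes in the columns $r<n$, and no differential hits $\theta=e_\lambda\theta$. Thus $e_\lambda\delta\ne0$.
\end{proof}

\subsection{Deformations which fix the curve}\label{S4.3}
Let $\PP=\PP(W)$ be the fiber of $Y$ over $X$, and let $Q=(W\otimes\cO_\PP)/\cO_\PP(-1)$. The restriction of $\cC$ to $\PP\times X$ is the smooth divisor of the tautological section $s$ of $\cO_\PP(1)\boxtimes\cO_X(1)$. The map $u\mapsto\mathrm{Res}(u\omega/s)$ identifies $Q(1)$ with the Hodge bundle $\EE$ on $\PP$.

Put $\cF=A\otimes\cO_\PP(-1)$. By Proposition \ref{nzd}, multiplication embeds $\cF$ as a subbundle of $B\otimes\cO_\PP$. Let $\alpha$ be a closed $(0,1)$-form on $X$ with values in $A^*\otimes T_X(-1)$ which represents the map $A\to H^1(T_X(-1))$. On $\PP\times X$, the pullback of the Kodaira-Spencer extension
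\[0\to T_X\to T_\cX|_X\to B\otimes\cO_X\to0\]
by $\cF\to B\otimes\cO$ is then represented by $s\alpha$. Trivializing $Y$ analytically near $X$, we obtain a $C^\infty$ lift
\[\sigma:\cF\to T_{Y\times_S\cX}|_{\PP\times X}=T_\PP\oplus T_\cX|_X,\qquad\bar\partial\sigma=s\alpha.\]
It is holomorphic along $\cC$, so its component normal to $\cC$ is a holomorphic map from $\cF$ to the bundle with fibers $H^0(C,N_{C/X})$, which is $T_\PP$. Subtracting this map, we may assume that $\sigma$ is tangent to $\cC$ along $\cC$.

The projection of $\sigma$ embeds $\cF$ as a holomorphic subbundle of $T_Y|_\PP$. Let $\cN\subset\Omega_Y|_\PP$ be its annihilator. It has rank $22-16=6$, and
\[\det\cN=K_Y\otimes\det\cF\cong\cO_\PP(-20).\]

Let $\mu:Y\dashrightarrow\bcM_3$ be the moduli map. It is defined outside codimension two. It is dominant, because a smooth quartic curve $f=0$ is a plane section of the smooth surface $f+w^4=0$. At a smooth curve $C$, the vectors in $\cF$ lift holomorphically along $C$, so $d\mu$ kills $\cF$. Viewing $\eta$ as a section of $K_{\bcM_3}\otimes\EE^{\otimes n}$, we conclude that $\mu^*\eta$ restricts to a nonzero section
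\begin{equation}\label{etaX}
\eta_X\in H^0(\PP,\det\cN\otimes\EE^{\otimes n})=H^0\big(\PP,Q^{\otimes n}(-i-1)\big),
\end{equation}
with values in the $\mathbb S_\lambda Q$-isotypic part.

\subsection{The leading term}
Fix a Hermitian metric on $W$. It identifies $Q$ with the orthogonal complement of $\cO_\PP(-1)$ in the trivial bundle $W$. For a section of a tensor product of copies of $Q$ and $\cO_\PP(-1)$, a tilde will denote the resulting $C^\infty$ function with values in a tensor power of $W$.

For a subset $I\subset\{1,\dots,n\}$ with three elements, apply $Q^{\otimes I}\to\det Q=\cO_\PP(1)$ to \eqref{etaX}. This gives a section $\eta_I$ of $\cO_\PP(-1)^{\otimes i}\otimes Q^{\otimes I^c}$. Using the Fubini-Study volume, let
\[t_I=\int_\PP\tilde\eta_I\ \in\ W^{\otimes i}\otimes W^{\otimes I^c}=W^{\otimes16}.\]
As $t_I$ is symmetric in the first $i$ factors, $\Phi(t_I)$ lies in $\bigwedge^iB\otimes B^{\otimes I^c}\cong\bigwedge^nB^*\otimes B^{\otimes I^c}$.

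\begin{prop}\label{lead}
The class $\delta$ has the leading term
\[\theta=\sum_{|I|=3}\pm\,\omega^{\otimes I}\otimes\Phi(t_I),\]
which lies in the $V_{\lambda'}$-isotypic part.
\end{prop}
\begin{proof}
\emph{Step 1: one marked point.} Let $\bar\Omega$ be the quotient of $\Omega_{Y\times_S\cX}|_{\PP\times X}$ by $\cN$. It is an extension
\[0\to\cF^*\to\bar\Omega\to\Omega_X\to0,\]
with a $C^\infty$ splitting given by $\sigma$. For a form $\phi$ on $X$, let $\hat\phi$ be its lift which is annihilated by $\sigma$. Since $\bar\partial\sigma=s\alpha$, we have $\bar\partial\hat\omega=\pm s\,\widehat{\alpha\lrcorner\,\omega}$. In particular, $u\mapsto u\hat\omega/s$ is a holomorphic section $\gamma$ of $\EE^*\otimes\bigwedge^2\bar\Omega(\cC)|_\cC$. We compute its boundary in $H^1(\PP\times X,\EE^*\otimes\bigwedge^2\bar\Omega)$.

A local holomorphic section $u$ of $\EE=Q(1)$ has an orthogonal lift $\tilde u$ to $W\otimes\cO_\PP(1)$. It satisfies $\bar\partial\tilde u=b(u)s$, where $b:\EE=T_\PP\to\Omega_\PP^{0,1}$ is the isomorphism given by the Fubini-Study metric. Away from $\cC$, the form $\bar\partial(\tilde u\hat\omega/s)$ equals
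\begin{equation}\label{xi}
\xi(u)=b(u)\,\hat\omega\ \pm\ \widehat{\tilde u\alpha\lrcorner\,\omega},
\end{equation}
which is smooth on all of $\PP\times X$. By the $\bar\partial$-lemma, $\tilde u\hat\omega/s$ therefore differs locally from a holomorphic extension of $\gamma(u)$ by a smooth section. So $\xi$ represents the boundary of $\gamma$.

\emph{Step 2: the Gysin class on $\cY$.} The Gysin image of $p^*\eta$ in $H^n(\cY,\Omega_\cY^{2n+6})$ comes from a section of the local cohomology sheaf $\mathcal H^n_Z(\Omega_\cY^{2n+6})$. Such a section is determined by its value at the generic point of $Z$, which here is
\begin{equation}\label{symb}
p^*\eta\wedge\frac{ds_1}{s_1}\wedge\dots\wedge\frac{ds_n}{s_n},
\end{equation}
with $s_j$ a local equation of $\cC_j$. Since $Z$ is normal, \eqref{symb} is a global section of $\Omega^{2n+6}_\cY(\sum\cC_j)|_Z$. The Gysin image is thus the iterated boundary of \eqref{symb} in the Koszul resolution of $\cO_Z$. This description commutes with restriction to $\PP\times X^n$.

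Over a smooth curve $C$, the form $p^*\eta$ is locally a sum of terms $\eta_0\wedge\beta_1\wedge\dots\wedge\beta_n$. Here $\eta_0\in\det\cN$, and $\beta_j$ is a $1$-form pulled back from $\cM_{3,1}$ which lifts a section $u_j$ of $\EE$. The map $\sigma$ sends a vector of $\cF$ to a holomorphic vector field along $C$ whose image in $\cM_{3,1}$ is vertical. This image is zero since $H^0(T_C)=0$. So $\sigma$ annihilates both $\beta_j$ and $ds_j$, and hence $\beta_j\wedge ds_j/s_j=\pm\gamma(u_j)$ modulo $\cN$.

It follows that the restriction of \eqref{symb} to the fiber of $Z$ over $X$ is the product of $\eta_X$ with $n$ copies of $\gamma$. Indeed, the two sections agree generically and the fiber is integral. The Koszul resolution is the tensor product of the resolutions of the $\cO_{\cC_j}$. So by Step 1, the Gysin class on $\PP\times X^n$ is represented by
\begin{equation}\label{prod}
\eta_X\cdot\xi_1\wedge\dots\wedge\xi_n,
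\end{equation}
where $\xi_j$ is the pullback of $\xi$ from the $j$-th factor, contracted with the $j$-th copy of $\EE$. This form depends $\bS_n$-equivariantly on $\eta$.

\emph{Step 3: integration over $\PP$.} The class $\delta$ is the integral of \eqref{prod} over $\PP$. The first term of \eqref{xi} has its antiholomorphic degree along $\PP$, and the second along $X$. So the only terms that contribute take the first term for $j$ in a set $I$ of three indices, and the second term for $j\notin I$.

Such a term contains $6+(n-3)$ differentials from $Y$, so its integral lies in $L^n$. To compute it modulo $L^{n+1}$, we may drop the hats and project its coefficient by
\[\det\cN\otimes\textstyle\bigwedge^{n-3}\cF^*=K_Y\otimes\bigwedge^i\cF\longrightarrow K_\PP\otimes\det B^*\otimes\bigwedge^iB.\]
This projection sends a wedge product of $n-3$ elements $a_r^*$ of the dual basis to the wedge product of the $sa_r$ over the complementary $i$ indices, with the sign of the corresponding permutation. The $j$-th factor for $j\notin I$ has the class $\sum_ra_r^*\otimes\tilde u_ja_r$ on $X$. Summing over the indices $r$ therefore gives $\Phi(s^{\otimes i}\otimes\bigotimes_{j\notin I}\tilde u_j)$.

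The three remaining factors give $\omega^{\otimes I}\prod_{j\in I}b(u_j)$. Since $\bigwedge^3b$ is the Fubini-Study volume form, with values in $\det\EE^*=K_\PP$, they have the effect of contracting $Q^{\otimes I}$ to $\det Q$ and integrating. The result is $\pm\omega^{\otimes I}\otimes\Phi(t_I)$.
\end{proof}

\begin{lemm}\label{tI}
We have $t_I\ne0$ for some $I$.
\end{lemm}
\begin{proof}
Let $r=n-3(i+1)$. Each choice of disjoint triples $I,I_1,\dots,I_i$ defines a contraction $Q^{\otimes n}\to(\det Q)^{i+1}\otimes Q^{\otimes r}$. On a fiber, the common kernel of these contractions is stable under $\GL_3\times\bS_n$. It does not contain the $\mathbb S_\lambda Q$-isotypic part, because $\lambda_3\ge i+1$. That part is irreducible under $\GL_3\times\bS_n$, so it meets the kernel trivially. Hence some contraction $\zeta\in H^0(\PP,Q^{\otimes r})$ of $\eta_X$ is nonzero.

For $k=1,\dots,i$, apply $\det:W^{\otimes4}\to\CC$ to the $k$-th factor of $t_I$ together with the three factors indexed by $I_k$. This sends $t_I$ to $\pm\int_\PP\tilde\zeta$. By the Borel-Weil theorem, $\zeta$ is the image of a constant tensor $x\in W^{\otimes r}$, so $\tilde\zeta$ is at each point an orthogonal projection of $x$. Therefore $\langle\int_\PP\tilde\zeta,x\rangle=\int_\PP|\tilde\zeta|^2>0$.
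\end{proof}

\begin{proof}[Proof of Theorem A]
The terms of $\theta$ in Proposition \ref{lead} have their factors $\omega$ in different positions, so they cannot cancel. By Lemma \ref{tI} and Proposition \ref{Phi}, $\theta$ is nonzero. It is traceless by Proposition \ref{Phi}, since $\omega$ is orthogonal to $\CC\omega\oplus B$. Lemma \ref{crit} gives $\Theta(\eta)\ne0$. As $\Theta$ is $\bS_n$-equivariant, this proves the theorem.
\end{proof}

\section{Automorphy}\label{S5}

In this section, we pass from $S$ to a Shimura variety and prove Theorem B.

\subsection{The Shimura variety}
Up to sign, the primitive lattice of a quartic surface is $\Lambda=\mathrm{II}_{18,2}\oplus\langle4\rangle$. The group $G=\SO(\Lambda_\QQ)$ has signature $(19,2)$ and is split at every prime. Let $\sJ=\SO(\Lambda\otimes\widehat\ZZ)$, and let $\sK\subset\sJ$ be the subgroup of index two acting trivially on the discriminant group. Then $\sK_p$ is hyperspecial for odd $p$, while $\sK_2\subset\sJ_2$ are Gross's paramodular groups of level $2$ \cite[Chapter 3]{La}.

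Let $S'\to S$ be the double cover which trivializes $\det\TT$. The period map is an open immersion of $S'$ into the Shimura stack $\Sh_\sK$. It is defined over $\QQ$, and it identifies $\TT$ with the standard local system, compatibly with Galois actions \cite[\S5]{MP}. The deck transformation is given by a reflection $g$ in a root of $\Lambda$. On the period domain, $g$ acts as $-g\in\sJ\smallsetminus\sK$. Hence $H^n(S,\TT^{[n]})$ is the subspace of $H^n(S',\TT^{[n]})$ on which the generator of $\sJ/\sK$ acts by $(-1)^n$.

By Weyl's construction \cite[\S19.5]{FH}, $\WW_\lambda=\mathrm{Hom}_{\bS_n}(V_{\lambda'},\TT^{[n]})$ comes from the irreducible representation of $G$ whose highest weight $\nu$ is the partition conjugate to $(\min(\lambda_1,21-\lambda_1),\lambda_2,\lambda_3)$. Twice its infinitesimal character consists of the numbers $2\nu_j+21-2j$ for $1\le j\le10$. Their complement in $\{1,3,\dots,25\}$ consists of the numbers $19+2k-2\nu'_k$ for $1\le k\le3$. So they form the set $\Sigma_\lambda$ of \eqref{Sigma}.

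Let $\IH^n_\lambda$ be the intersection cohomology of the Baily-Borel compactification of $\Sh_\sK$ with coefficients in $\WW_\lambda\otimes\overline\QQ_\ell$, defined by taking invariants at a neat level. The following statement combines Zucker's conjecture (a theorem of Looijenga and Saper-Stern), the classification of Arthur and Ta\"ibi \cite{Art,Tai}, and Zhu's description of the Galois action \cite[Chapter 9]{Zhu}.

\begin{theo}\label{Zhu}
Let $n\le19$. There is a finite decomposition $\IH^n_\lambda=\bigoplus\Pi_f^\sK\otimes \IH^n_\lambda(\Pi_f)$ of Hecke and Galois modules, whose nonzero summands have the following properties.
\begin{enumerate}
\item $\Pi_f$ is the finite part of a discrete automorphic representation $\Pi$ of $G$ such that $\Pi_\infty$ is cohomological in degree $n$.
\item The Arthur parameter of $\Pi$ is $\psi=\bigoplus_j\pi_j[d_j]$ with the $\pi_j$ regular and self-dual. The weights of the summands are the elements of $\pm\Sigma_\lambda$, each occurring once.
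\item Every Jordan-H\"older factor of $\IH_\lambda^n(\Pi_f)$ is a Tate twist of a constituent of $r_\ell(\pi_j)$, for some $j$ with $d_j\ge20-n$.
\end{enumerate}
\end{theo}

The inequality in (3) reflects the fact that $\pi_j[d_j]$ contributes only to the degrees $20-d_j,22-d_j,\dots,18+d_j$.

\subsection{Proof of Theorem B}\label{S5.2}
Only finitely many $\pi_j$ occur in Theorem \ref{Zhu}. Let $\ell$ be an odd prime such that all those with $d_j\geq20-n$ have irreducible $r_\ell(\pi_j)$. By Lemma \ref{irred}, these primes contain a set of positive density which works for all $\lambda$. For $n\le17$, we have $d_j\ge3$, so $\pi_j$ has rank at most $6$ and almost every $\ell$ is allowed.

The map $\Theta$ is induced by algebraic correspondences over $\QQ$, so it is compatible with the comparison between \'etale and de Rham cohomology \cite{Bei}. By Theorem A, its kernel does not have the Hodge-Tate weight $n+6$. Hence, if $\rho$ is an irreducible summand of $\sT_{\lambda,\ell}$, then $\rho(3)$ is a subquotient of the lowest weight part $W_nH^n(S,\WW_\lambda)\otimes\overline\QQ_\ell$. The restriction map from $\IH^n_\lambda$ to $W_nH^n(S',\WW_\lambda)\otimes\overline\QQ_\ell$ is surjective \cite{PS}, and it commutes with the Galois group and with $\sJ/\sK$. Thus $\rho(3)$ occurs in $\IH^n_\lambda(\Pi_f)$ for some $\Pi$ such that
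\begin{equation}\label{AL}
\Pi_2\text{ has a nonzero $\sK_2$-fixed vector on which $\sJ_2\smallsetminus\sK_2$ acts by }(-1)^n.
\end{equation}

By Theorem \ref{Zhu} and our choice of $\ell$, $\rho$ is a Tate twist of $r_\ell(\pi)$ for a summand $\pi[d]$ of $\psi$ with $d\ge20-n$. Now $\rho$ is pure of weight $n+6$, and its largest Hodge-Tate weight is $n+6$. So the twist is trivial, and $\pi$ has motivic weight $n+6$. The largest weight of $\pi[d]$ is then $n+5+d\le25$, which forces $d=20-n$.

The representation $\pi$ is unramified at odd primes because $\Pi$ is. Since $\bcM_{3,n}$ is smooth and proper over $\ZZ$, $\rho$ is unramified at $2$, and so is $\pi$ by local-global compatibility. Finally, each $r_\ell(\pi)$ has the Hodge-Tate weight $n+6$ exactly once, so the number of summands is $\dim H_\lambda^{n+6,0}$. \qed

\medskip
Call an irreducible Galois representation \emph{wide} if it has both $0$ and $n+6$ as Hodge-Tate weights.

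\begin{coro}\label{euler}
For $\lambda$ with at most three rows, $|\lambda|=n\le19$ and $\ell$ as in Theorem B, the wide part of $e_c(\cM_3,\VV_\lambda)=\sum_k(-1)^k[H^k_c(\cM_3,\VV_\lambda)]$ is $\sT_{\lambda,\ell}$.
\end{coro}
\begin{proof}
A stack of dimension less than $n+6$ has no wide constituent in its compactly supported cohomology. So the equivariant Euler characteristics of $\bcM_{3,n}$ and of the $n$-fold fibered power of the universal curve over $\cM_3$ have the same wide part. For $\bcM_{3,n}$, only the middle degree contributes, and the coefficient of $V_{\lambda'}$ is $(-1)^n\sT_{\lambda,\ell}$ by Theorem B. For the fibered power, the coefficient of $V_{\lambda'}$ is $(-1)^ne_c(\cM_3,\VV_\lambda)$ plus a combination of Tate twists of $e_c(\cM_3,\VV_\kappa)$ with $|\kappa|<n$. The Hodge-Tate weights of each such twist lie in an interval of length $|\kappa|+6$, so it has no wide part.
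\end{proof}

\section{The motives for $n\le17$}\label{S6}

In this section, we prove Theorem C. By Lemma \ref{conc} and \S\ref{S5.2}, for almost all $\ell$ each of the five $\sT_{\lambda,\ell}$ is an irreducible $r_\ell(\pi)$, with $\pi$ of level one and motivic weight $n+6$. For $n=16$, Theorem \ref{lists} gives $\pi=\Sym^2\Delta_{11}$. From now on $n$ is $15$ or $17$, and we keep $\Pi$ and $\psi$ from \S\ref{S5.2}. The relevant sets are
\begin{align*}
\Sigma_{(5,5,5)}&=\{1,3,5,7,9,17,19,21,23,25\},&
\Sigma_{(9,5,3)}&=\{1,5,7,9,11,15,17,21,23,25\},\\
\Sigma_{(11,3,3)}&=\{3,5,7,9,11,13,15,21,23,25\},&
\Sigma_{(7,7,3)}&=\{1,3,5,11,13,15,17,21,23,25\}.
\end{align*}
Write $\psi=\pi[20-n]\oplus\psi'$. In each case, the weights of $\psi'$ are at most $17$.

\subsection{The remaining summands}
We first use \eqref{AL}, in which the sign is now $-1$.

\begin{lemm}\label{local}
Either $\psi$ has level one, or exactly one summand of $\psi$ is ramified. In the second case, this summand is $\tau[1]$ with
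\[\tau\in\{E_9^-,\ E_{13}^-,\ E_{17}^-,\ E_{15,5}^-,\ E_{17,7}^-\},\]
and the character attached to $\Pi_2$ in its Arthur packet is trivial.
\end{lemm}
\begin{proof}
Write $\Pi_2$ as the Langlands quotient of a representation induced from essentially square integrable representations of general linear groups and a tempered representation $\Pi_0$ of a smaller orthogonal group. We have the Iwasawa decomposition $G(\QQ_2)=P\sJ_2$, and $\sJ_2$ meets a standard Levi subgroup in a product of groups $\GL_k(\ZZ_2)$ and the analogue of $\sJ_2$ \cite[Chapter 3]{La}. So \eqref{AL} implies that the inducing representations of the linear groups are unramified characters, and that $\Pi_0$ again satisfies \eqref{AL} unless its group is trivial.

By the local theorem of Lachauss\'ee \cite[Introduction]{La}, a tempered representation with paramodular invariants is either unramified or has conductor $2$, and in the latter case the sign in \eqref{AL} is its root number. Hence the Langlands parameter $\phi$ of $\Pi_2$ is trivial on inertia, and its monodromy operator has rank at most one. If the rank is one, then $\phi$ has root number $-1$ and its $L$-packet is a singleton.

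Let $\phi_\psi$ be the Langlands parameter associated with $\psi_2$. By \cite{HLLZ}, it has the same infinitesimal parameter as $\phi$, and its monodromy operator lies in the closure of the orbit of that of $\phi$. The closure of an orbit of rank one adds only $0$. So either $\phi_\psi$ is unramified, or $\phi_\psi=\phi$ has monodromy of rank one.

In the latter case, exactly one summand $\tau[d]$ is ramified. It has $d=1$, conductor $2$ and local root number $-1$, and Theorem \ref{lists} (3) gives the list. Moreover, $\Pi_2$ is the unique member of the $L$-packet of $\phi_\psi$. So its character is trivial, by \cite[Proposition 7.4.1]{Art} and the fact that Arthur packets are multiplicity free \cite{Moe}.
\end{proof}

By Theorem \ref{lists} (1), every summand of $\psi'$ other than $\tau$ is one of
\begin{equation}\label{blocks}
[d]\ \ (d\text{ even}),\qquad\Delta_{11}[d]\ \ (d=1,3,5,7),\qquad\Delta_{15}[d]\ \ (d=1,3),\qquad\Delta_{17}.
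\end{equation}
In particular, the weights $1$ and $3$ can occur in $\psi'$ only through a summand $[d]$.

\begin{lemm}\label{global}
Suppose that $1$ is a weight of $\psi'$. Then $\psi$ has a ramified summand $\tau$. If $\tau=E_w^-$ has rank two, then the number of odd positive integers less than $w$ which are not in $\Sigma_\lambda$ is odd.
\end{lemm}
\begin{proof}
The parameter $\psi$ contains a summand $[d]$ with $d$ even, and all its other summands $\pi_j[d_j]$ have $d_j$ odd and $\pi_j$ symplectic. Suppose that $\psi$ has level one. Then $\psi_2=\vartheta\oplus\vartheta^\vee\oplus[d]$ with $\vartheta$ unramified. So $\Pi_2$ is a constituent of a representation induced from an unramified representation of a linear group and the trivial representation of $\SO_{d+1}$ \cite[\S2.4]{Art}. By the Iwasawa decomposition, $\sJ_2$ acts trivially on the $\sK_2$-invariants of this induced representation. This contradicts \eqref{AL}.

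Now let $\tau=E_w^-$, and let $w$ be the $j$-th smallest element of $\Sigma_\lambda$. We evaluate the multiplicity formula \cite{Tai} on the element $z$ of the component group of $\psi$ which corresponds to $\tau$. Among the other summands, only $[d]$ contributes to Arthur's sign character. So this character takes on $z$ the value of the global root number
\[\varepsilon(\tau)=-(-1)^{(w+1)/2}.\]
The local characters at the finite places are trivial, by Lemma \ref{local}.

The archimedean packet is an Adams-Johnson packet \cite{AMR}. Its members are obtained by assigning the negative definite plane of $\Lambda_{\mathbb R}$ to one of the summands of $\psi$, and their characters are restrictions of those of discrete series \cite[\S3.2]{Tai}. For $\Pi_\infty$, this summand is not $\tau$, since otherwise $\Pi_\infty$ would be a discrete series and would have cohomology only in degree $19$. So the character of $\Pi_\infty$ has the same value on $z$ as for the compact form of $G$, namely $(-1)^j$ \cite[Appendix A]{CR}. Indeed, the generic discrete series of the split form has a negative plane exactly in the odd positions, counted from the smallest weight.

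The multiplicity formula now says that $(w+1)/2-j$ is odd. This is the number in the statement.
\end{proof}

\subsection{Proof of Theorem C}
In each case, we use Theorem \ref{lists} and the fact that the weights of $\pi[20-n]$ lie in $\pm\Sigma_\lambda$.

\emph{The case $\lambda=(11,3,3)$.} Since $1\notin\Sigma_\lambda$, there is no summand $[d]$, so $3$ is a weight of $\pi[3]$. Again because $1\notin\Sigma_\lambda$, $\pi$ must have the weight $5$. As $17\notin\Sigma_\lambda$, we get $\pi=\Delta_{23,13,5}$.

\emph{The case $\lambda=(5,5,5)$.} The candidates are $\Delta_{21}$ and $\Delta_{21,5}$. For $\Delta_{21}$, the positive weights of $\psi'$ are $1,3,5,7,9$. By Lemma \ref{global}, there is a ramified summand, which must be $E_9^-$. No odd number below $9$ is missing from $\Sigma_\lambda$, contradicting that lemma. So $\pi=\Delta_{21,5}$.

\emph{The case $\lambda=(7,7,3)$.} The candidates are $\Delta_{23}$, $\Delta_{23,13}$ and $\Delta_{23,15,3}$. For the first two, $1$ is a weight of $\psi'$, so there is a ramified summand $\tau$. Since $7,9\notin\Sigma_\lambda$, it is $E_{13}^-$, $E_{17}^-$ or $E_{15,5}^-$. Lemma \ref{global} excludes $E_{13}^-$ and $E_{17}^-$, as the missing numbers are $7$ and $9$. If $\tau=E_{15,5}^-$, then $15$ is not a weight of $\pi[3]$, so $\pi=\Delta_{23}$. The weight $13$ must then come from \eqref{blocks}. But every such summand with the weight $13$ also has the weight $9$ or $15$, which is impossible. So $\pi=\Delta_{23,15,3}$.

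\emph{The case $\lambda=(9,5,3)$.} The candidates are $\Delta_{23}$, $\Delta_{23,7}$ and $\Delta_{23,9}$. For $\Delta_{23}$, the numbers $5,7,9$ are weights of $\psi'$. None of them comes from \eqref{blocks}, since $3,13\notin\Sigma_\lambda$, and no $\tau$ has all three. For $\Delta_{23,7}$, the positive weights of $\psi'$ are $1,11,15,17$. Then $\tau=E_{17}^-$ and the missing numbers are $3$ and $13$, contradicting Lemma \ref{global}. So $\pi=\Delta_{23,9}$. \qed

\begin{rema}
As a check, the weights left over in each row of Theorem C can be filled by the known cusp forms, with a ramified summand whose sign, when there is one, agrees with \eqref{AL}. In the order of the table, we obtain the parameters
\begin{gather*}
\Delta_{21,5}[5],\qquad \Sym^2\Delta_{11}[4]\oplus\Delta_{11}[3]\oplus E_7^+,\qquad \Delta_{23,9}[3]\oplus\Delta_{17}\oplus E_{15,5}^-\oplus[2],\\
\Delta_{23,13,5}[3]\oplus E_9^-,\qquad\Delta_{23,15,3}[3]\oplus\Delta_{11}.
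\end{gather*}
\end{rema}

\end{document}
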